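\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Sums of independent non-Hermitian random matrices]{Universality and a local law for sums of independent non-Hermitian random matrices}
\author{Claude}
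\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of a sum of independent $n\times n$ random matrices, each of Hilbert--Schmidt norm at most $n^{-\eps}$. The entries of a summand may be discrete and arbitrarily dependent. Under conditions on the covariance of the sum alone, we prove that its empirical spectral distribution is asymptotically that of the Gaussian matrix with the same mean and covariance. In the bulk this holds down to the optimal scale $n^{-1/2+o(1)}$, and the least singular value is at least $n^{-1-o(1)}$.

In particular, the normalized sum of $n^{1+\eps}$ independent copies of any bounded centered matrix with Ginibre covariance obeys the local circular law. The bound $n^{-\eps}$ cannot be replaced by any positive constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be an $n\times n$ matrix with eigenvalues $\lambda_1(B),\dots,\lambda_n(B)$ and singular values $\sigma_1(B)\ge\dots\ge\sigma_n(B)$. Its \emph{empirical spectral distribution} (ESD) is
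$$\mu_B:=\frac1n\sum_{j=1}^n\delta_{\lambda_j(B)},$$
and its Hilbert--Schmidt norm is $\|B\|_2:=\sqrt{\tr B^*B}$. A real (complex) \emph{Ginibre matrix} has independent centered real (circularly symmetric complex) Gaussian entries of variance $1/n$. Its ESD converges to the \emph{circular law}, the uniform distribution on the unit disk.

Following work of Girko \cite{Gi}, Bai \cite{Bai} and many others, Tao and Vu proved that the law of the entries is irrelevant, even after a deterministic shift.

\begin{theorem}[Tao--Vu, \cite{TV}]\label{thm:TV}
Let the entries of $\sqrt n\,S$ be iid copies of a fixed variable with mean zero and variance one. Let $\Gamma$ be a Ginibre matrix, and let $M$ be deterministic with $\|M\|_2^2=O(n)$. Then $\mu_{M+S}-\mu_{M+\Gamma}\to0$ weakly in probability.
\end{theorem}

Wood \cite{Wo} extended this to sparse matrices with $n^\eps$ nonzero entries per row. For $M=0$, Rudelson and Tikhomirov \cite{RT} allowed any diverging number. Bourgade, Yau and Yin \cite{BYY} proved, for dense matrices with independent entries, that the circular law persists on all scales $n^{-a}$ with $a<1/2$.

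For dependent entries, the known results rely on special structure or on smoothness. The first kind includes correlated mirror pairs \cite{NO1}, block matrices \cite{NO2} and exchangeable entries \cite{ACW}. The second includes unconditional log-concave ensembles \cite{AC} and the inhomogeneous elliptic law of Han and Song \cite{HS}. The work closest to ours is that of Alt and Kr\"uger \cite{AK}, who prove a local law for dense centered matrices with decaying correlations. There a lower bound on the least singular value is a hypothesis, which is verified when the entries have bounded conditional densities.

The Hermitian theory goes much further. Brailovskaya and van Handel \cite{BvH} showed that a sum of small independent random matrices, with arbitrary dependence inside each summand, has nearly the same spectrum as the Gaussian matrix with the same mean and covariance. Applied to a non-Hermitian sum $X$, their theory describes the singular values of $X-z$ on large scales. It does not determine the eigenvalues of $X$, which are sensitive to a single very small singular value of $X-z$. The usual bounds on the least singular value expose one row at a time or use a density, and a general sum offers neither possibility.

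\section{New results}

We prove a non-Hermitian universality principle for such sums.

\begin{definition}[Gaussian model]
Let $Z_1,\dots,Z_k$ be independent, centered, complex $n\times n$ random matrices, where $k=k(n)$ is arbitrary. Put $S:=Z_1+\dots+Z_k$. The \emph{Gaussian model} of $S$ is the centered Gaussian matrix $\Gamma$ whose $2n^2$ real coordinates have the same covariance as those of $S$.
\end{definition}

\begin{assumption}\label{ass}
There are constants $\eps,c,K>0$ such that, for all large $n$:
\begin{enumerate}[(i)]
\item $\|Z_i\|_2\le n^{-\eps}$ almost surely, for every $i$;
\item $\E|x^*Sy|^2\le K/n$ for all unit vectors $x,y\in\C^n$;
\item $\E(\Re\tr A^*S)^2\ge \frac cn\sum_{a,b}(\Re A_{ab})^2$ for every complex matrix $A$.
\end{enumerate}
\end{assumption}

Condition (iii) says that the covariance of $S$ dominates $c$ times that of a real Ginibre matrix. It can hold for real as well as complex $S$. We state the simplest case first.

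\begin{theorem}\label{thm:simple}
Suppose $S$ satisfies Assumption \ref{ass}(i) and has the covariance of a real or complex Ginibre matrix. Then $\mu_S$ converges weakly in probability to the circular law. Moreover, for $|z_0|<1$, $0<a<1/2$ and $\varphi\in C_c^\infty(\C)$,
$$n^{2a-1}\sum_{j=1}^n\varphi\big(n^a(\lambda_j(S)-z_0)\big)\longrightarrow\frac1\pi\int\varphi\,d^2z\quad\text{in probability.}$$
\end{theorem}

For general means and covariances we have the following analogue of Theorem \ref{thm:TV}.

\begin{theorem}\label{thm:main}
Let $S$ satisfy Assumption \ref{ass}, and let $M$ be deterministic with $\|M\|_2^2=O(n)$. Then $\mu_{M+S}-\mu_{M+\Gamma}\to0$ weakly in probability.
\end{theorem}

Both theorems follow from a result which identifies the limit. By (iii) we may write $\Gamma=\Gamma'+\sqrt c\,N$, where $N$ is real Ginibre and $\Gamma'$ is an independent centered Gaussian matrix. Set
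$$L(B;y):=\frac1{2n}\log\det(B^*B+y^2),\qquad f_n(z,y):=\E L(M+\Gamma'-z;y).$$
Jensen's inequality gives
\begin{equation}\label{eq:fn}
\log y\le f_n(z,y)\le\tfrac12\log\big((|z|+C)^2+y^2\big).
\end{equation}
Each derivative of $f_n$ is bounded on compact subsets of $\C\times(0,\infty)$, uniformly in $n$. Hence every subsequence has a further subsequence along which
\begin{equation}\label{eq:conv}
f_n\longrightarrow f\quad\text{locally uniformly, with all derivatives.}
\end{equation}
In that case $\partial_yf(z,y)=\int y(x^2+y^2)^{-1}\nu_z(dx)$, where $\nu_z$ is the limit of the expected singular value distribution of $M+\Gamma'-z$. Define the \emph{bulk} to be the open set
$$\Omega:=\Big\{z:\ c\int x^{-2}\,\nu_z(dx)>1\Big\}.$$
The equation $y=c\,\partial_yf(z,y)$ has a positive root exactly when $z\in\Omega$. This root $y_z$ is unique and smooth in $z$. Put
\begin{equation}\label{eq:rho}
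2\pi\rho(z):=\Delta\Big(f(z,y_z)-\frac{y_z^2}{2c}\Big)=\Big(\Delta_zf+\frac{c\,|\nabla_z\partial_yf|^2}{1-c\,\partial_y^2f}\Big)(z,y_z)
\end{equation}
on $\Omega$, and $\rho:=0$ elsewhere.

\begin{theorem}\label{thm:local}
Assume the hypotheses of Theorem \ref{thm:main} and \eqref{eq:conv}. Let $X$ be either $M+S$ or $M+\Gamma$.
\begin{enumerate}[(a)]
\item $\rho$ is a probability density, and $\mu_X\to\rho\,d^2z$ weakly in probability.
\item For $z_0\in\Omega$, $0<a<1/2$ and $\varphi\in C_c^\infty(\C)$,
$$n^{2a-1}\sum_{j=1}^n\varphi\big(n^a(\lambda_j(X)-z_0)\big)\longrightarrow\rho(z_0)\int\varphi\,d^2z\quad\text{in probability.}$$
\item For every $\delta>0$, $\Prob(\sigma_n(X-z)\le n^{-1-\delta})\to0$, uniformly for $z$ in compact subsets of $\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}[Examples]
Let $U_1,\dots,U_k$ be iid and centered, with Ginibre covariance and $\|U_i\|_2=O(\sqrt n)$. Theorem \ref{thm:simple} applies to $k^{-1/2}\sum U_i$ once $k\ge n^{1+\eps}$. For instance, $U_i$ may be a uniform Pauli string times a uniform fourth root of unity. It may also be $\sqrt n\,uv^{T}$ for any independent, centered, isotropic real unit vectors $u,v$.

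Theorems \ref{thm:main} and \ref{thm:local} also cover $T(Y)$, where $Y$ is a normalized sparse iid sign matrix with $n^\eps$ nonzero entries per row on average, and $T$ is any linear map of $\mathbb R^{n^2}$ with $\|T\|,\|T^{-1}\|=O(1)$. Here the correlations need not decay in any sense.
\end{remark}

\begin{remark}[Sharpness]
The bound $n^{-\eps}$ in (i) cannot be replaced by a constant $h>0$. Take one summand for each entry, equal to $\pm h$ with probability $1/(2h^2n)$ each and to $0$ otherwise. Then $S$ has Ginibre covariance, but a fraction $e^{-1/h^2}+o(1)$ of its rows vanish, so $\mu_S$ keeps an atom at $0$. We do not treat bounds that tend to zero more slowly than every power of $n$. The exponents $1/2$ in (b) and $-1$ in (c) are optimal already for Ginibre matrices.
\end{remark}

\begin{remark}
Compared with \cite{AK}, we need no density, no assumed singular value bound and no decay of correlations, and we allow sparsity and a mean. On the other hand, (iii) is stronger than the flatness condition of \cite{AK}, and we obtain no rate of convergence.
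\end{remark}

\subsection{Overview and outline}
We use Girko's Hermitization \cite{Gi} and control the resolvent down to the scale $n^{-1+\beta}$, in finitely many steps. Each step adds a small Ginibre matrix, which improves the scale, and then trades Gaussian noise for a random subset of the summands. This alternation is the zigzag strategy of \cite{CEH,EHR}.

The new ingredient is the trading step. It has no entrywise expansion to rely on. Instead we measure a summand $Z$ by the Hilbert--Schmidt norm of $|G|^{1/2}Z|G|^{1/2}$, where $G$ is the resolvent. The induction shows that this weighted norm stays within a logarithmic factor of $\|Z\|_2$ on all scales. Lindeberg replacement therefore remains possible slightly below the scale $1/n$. This transfers a least singular value bound from a matrix with a tiny Gaussian component, with no Littlewood--Offord theory. The same two-resolvent estimate, applied to the identity matrix, gives the local density of eigenvalues.

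Section \ref{sec:reduce} deduces Theorems \ref{thm:simple} and \ref{thm:main} from Theorem \ref{thm:local}. Sections \ref{sec:res}--\ref{sec:complete} and Appendix \ref{sec:mass} prove Theorem \ref{thm:local}.

\subsection{A remark on Brown measures}
Formula \eqref{eq:rho} is not new. It is the density of the Brown measure of an operator plus a free circular element of variance $c$; see \cite{BCC,Zh,BYZ}. The scalar relation in Lemma \ref{lem:zig} is the subordination relation of \cite{Bi}. We need the fact that $\Omega$ carries all of the mass, even if its boundary has positive area, and we prove this directly.

\subsection{Notation}
Asymptotic notation refers to $n\to\infty$. Constants $C$ may depend on all fixed parameters, but the exponent in $\Lambda^{O(1)}$ is always absolute. A family of events holds \emph{with overwhelming probability} (w.o.p.) if, for each $p$, the failure probabilities are $O_p(n^{-p})$ uniformly over the family. In such statements $o(1)$ is a deterministic bound. We write $\|\cdot\|$ for the operator norm, and $\langle R\rangle:=\frac1{2n}\tr R$ for $2n\times2n$ matrices $R$. Finally,
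$$\wh A:=\begin{bmatrix}0&A\\A^*&0\end{bmatrix},\qquad J:=\begin{bmatrix}I&0\\0&-I\end{bmatrix},\qquad A_0:=n^{-1/2}I.$$

\section{Proof of Theorems \ref{thm:simple} and \ref{thm:main}}\label{sec:reduce}

In this section we take Theorem \ref{thm:local} for granted.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every subsequence has a further subsequence satisfying \eqref{eq:conv}. Along it, both ESDs converge in probability to $\rho\,d^2z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
In the real case take $c=1$ and $\Gamma'=0$. Then $f=\frac12\log(|z|^2+y^2)$, so $\Omega$ is the open unit disk, $y_z^2=1-|z|^2$, and $\rho=1/\pi$ on $\Omega$.

In the complex case take $c=1/2$, so that $\Gamma'$ is $\ii/\sqrt2$ times a real Ginibre matrix. It is classical \cite{Gi,Bai} that $\partial_yf_n(z,y)$ converges to the unique positive solution $m$ of
$$m=\frac{y+m/2}{|z|^2+(y+m/2)^2}.$$
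Together with \eqref{eq:fn}, this gives \eqref{eq:conv}. We have $m=2y$ if and only if $|z|^2+4y^2=1$, so $\Omega$ is again the open unit disk. Theorem \ref{thm:local}(a) for $\Gamma$, the circular law for $\Gamma$, and the continuity of $\rho$ on $\Omega$ show that $\rho=1/\pi$ there.
\end{proof}

\section{Resolvent estimates}\label{sec:res}

Let $H=\wh B$. Put $G(w):=(H-w)^{-1}$ and $W(y):=\Im G(\ii y)=y(H^2+y^2)^{-1}$. Throughout, $A$ denotes a deterministic matrix with $\|A\|_2=1$. We follow three real functions of $H$:
\begin{align*}
m(y)&:=\langle W(y)\rangle,\\
q_A(y_1,y_2)&:=\tr W(y_1)\wh AW(y_2)\wh A,\\
u_A(y_1,y_2)&:=n^{-1/2}(y_1+y_2)\tr\wh AH(H^2+y_1^2)^{-1}(H^2+y_2^2)^{-1}.
\end{align*}
Even functions of $H$ are block diagonal, and odd functions are off-diagonal. Also $\tr Jg(H)=0$ for every function $g$, $JG(w)=-G(-w)J$, and $\wh{\ii A}=\ii J\wh A$. Hence, for $w_1=\pm\ii y_1$ and $w_2=\pm\ii y_2$,
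\begin{equation}\label{eq:traces}
\begin{aligned}
\tr G(w_1)\wh AG(w_2)&=\sqrt n\,\frac{w_1+w_2}{y_1+y_2}\,u_A(y_1,y_2),\\
\tr JG(w_1)\wh AG(w_2)&=\ii\sqrt n\,\frac{w_2-w_1}{y_1+y_2}\,u_{\ii A}(y_1,y_2).
\end{aligned}
\end{equation}
When $H=\wh{B-z}$, differentiating $L=L(B-z;y)$ gives
\begin{equation}\label{eq:Lder}
\partial_yL=m(y),\qquad\Delta_zL=q_{A_0}(y,y),\qquad\nabla_z\partial_yL=\tfrac12(u_{A_0},u_{\ii A_0})(y,y).
\end{equation}

\subsection{Weighted norms}
For $n^{-2}\le\eta\le n$ define
$$D_\eta(H):=(H^2+\eta^2)^{-1/2}+n^{-2},\qquad\|R\|_D:=\|D^{1/2}RD^{1/2}\|_2.$$
The norm $\|R\|_D$ is increasing in $D\ge0$. The weight $D=D_\eta(H)$ is block diagonal, and $\|D\|\le2/\eta$. For $y\ge\eta$ we have $G(\pm\ii y)=D^{1/2}gD^{1/2}$ with $\|g\|\le1$. Functional calculus also gives, for $\eta\le y\le n$,
\begin{equation}\label{eq:dyadic}
D_y\le D_\eta\le\frac y\eta D_y,\qquad D_\eta\le C\Big(n^{-2}+\sum_{l\ge0:\,2^l\eta\le n^2}W(2^l\eta)\Big).
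\end{equation}
Consequently, if $m(y_1)$ and $q_A(y_1,y_2)$ are $O(1)$ for all $y_1,y_2\ge t$, where $\eta\le t\le1$, then
\begin{equation}\label{eq:apriori}
\langle D_\eta\rangle+\|\wh A\|_{D_\eta}\le C\,\frac t\eta\,\log n.
\end{equation}

From now on $\Lambda=n^\lambda$ for some fixed $\lambda\in(0,1/4]$. We call $H$ \emph{$(\Lambda,\eta)$-regular for $A$} if $\langle D\rangle\le\Lambda$ and $\|\wh A\|_D\le\Lambda$, where $D=D_\eta(H)$. The scalar matrix $P_\eta:=\sqrt{\eta/n}\,I_{2n}$ then satisfies $\|P_\eta\|_D\le2\Lambda$.

\begin{lemma}\label{lem:pert}
Let $D=D_\eta(H)$, and let $E$ be Hermitian with $\|D^{1/2}ED^{1/2}\|\le1/2$. For $y\ge\eta$ we have $(H+E\mp\ii y)^{-1}=D^{1/2}g'D^{1/2}$ with $\|g'\|\le2$. Moreover, $D_\eta(H+E)\le C(\log n)D$.
\end{lemma}

\begin{proof}
The resolvent identity gives $g'=(1+gD^{1/2}ED^{1/2})^{-1}g$. In particular $\Im(H+E-\ii y)^{-1}\le2D$. Now use \eqref{eq:dyadic}.
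\end{proof}

\begin{lemma}\label{lem:dom}
Let $H_0=\wh{B_0}$ be deterministic with $\langle D_\eta(H_0)\rangle\le\Lambda$, where $1/n\le\eta\le1$. Let $H=H_0+\sqrt t\,\wh N$ with $t\le\Lambda\eta$. Then $D_\eta(H)\le\Lambda^5D_\eta(H_0)$ w.o.p.
\end{lemma}

\begin{proof}
Put $y:=\Lambda^4\eta$ and $D_y(H_0)=\diag(D_1,D_2)$. Chevet's inequality \cite[Section 8.7]{Ve}, applied to real and imaginary parts, gives
$$\E\|R_1NR_2\|\le Cn^{-1/2}\big(\|R_1\|\|R_2\|_2+\|R_1\|_2\|R_2\|\big).$$
So $\sqrt t\,\|D_1^{1/2}ND_2^{1/2}\|$ has mean at most $C\sqrt{t\Lambda/y}\le C/\Lambda$. As a function of the standard Gaussian entries of $\sqrt nN$, it has Lipschitz constant at most $2\sqrt{t/n}/y\le2\Lambda^{-3}$. It is therefore at most $1/2$ w.o.p. Apply Lemma \ref{lem:pert} at scale $y$, and then \eqref{eq:dyadic}.
\end{proof}

\subsection{Adding a Ginibre matrix}

\begin{lemma}\label{lem:zig}
In the setting of Lemma \ref{lem:dom}, suppose $H_0$ is $(\Lambda,\eta)$-regular for $A$. For $y_1,y_2\ge\eta$ put $\omega_a:=y_a+t\,\E m(y_a)$. Let $u,q$ be evaluated for $H$ at $(y_1,y_2)$, and let $u^0,q^0$ be evaluated for $H_0$ at $(\omega_1,\omega_2)$. Let $m^0$ be the function $m$ of $H_0$. Then, w.o.p.,
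\begin{gather}
m(y_a)=m^0(\omega_a)+O(\zeta),\qquad \E m(y_a)=m^0(\omega_a)+O(\zeta),\label{eq:zigm}\\
\Big(1-t\,\frac{m^0(\omega_1)-m^0(\omega_2)}{\omega_1-\omega_2}\Big)u_A=u_A^0+O(\zeta\eta^{-1/2}),\label{eq:zigu}\\
|q_A-q_A^0|\le t\big(|u_Au_A^0|+|u_{\ii A}u^0_{\ii A}|\big)+O(\zeta),\label{eq:zigq}
\end{gather}
where $\zeta=\Lambda^{O(1)}(n\eta)^{-1/2}$. The quotient is read as a derivative if $\omega_1=\omega_2$. When $y_1=y_2$, we have more precisely
\begin{equation}\label{eq:zigexact}
q_A=q_A^0+\tfrac t4\big(u_Au_A^0+u_{\ii A}u_{\ii A}^0\big)+O(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
The exponent in $\zeta$ may grow from line to line. Let $D:=D_\eta(H_0)$ and $V:=\sqrt t\,\wh N$. For $a=1,2$ choose a sign, and put $G_a:=(H\mp\ii y_a)^{-1}$ and $F_a:=(H_0\mp\ii\omega_a)^{-1}$. Write $[R]:=\|D^{-1/2}RD^{-1/2}\|$. Then $[F_a]\le1$, and $[G_a]\le\Lambda^5$ w.o.p. by Lemma \ref{lem:dom}. For $P,Q\in\{\wh A,P_\eta,JP_\eta\}$ and arbitrary $R,R',E$,
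\begin{equation}\label{eq:multi}
\begin{gathered}
|\langle R\rangle|\le\Lambda[R],\qquad|\tr RPR'Q|\le4\Lambda^2[R][R'],\\
[RER']\le\frac{2\|E\|}\eta[R][R'].
\end{gathered}
\end{equation}
The integrands below are polynomially bounded in $n$, so exceptional events do not affect the expectations.

Consider $\langle R\rangle$ and $\tr RPR'Q$ with $R,R'\in\{G_1,G_2,F_1,F_2\}$. By \eqref{eq:multi}, w.o.p. these quantities are at most $\Lambda^{O(1)}$, and their gradients in the entries of $\sqrt nN$ have norm at most $\Lambda^{O(1)}\sqrt{t/n}/\eta$. The Gaussian inequality $\|h-\E h\|_{L^p}\le C_p\|\,|\nabla h|\,\|_{L^p}$ of \cite{Pi} shows that each lies within $\zeta$ of its mean w.o.p.

For deterministic $R$, a direct computation gives
$$\cS[R]:=\E\,VRV=t\langle R\rangle-t\langle JR\rangle J+\frac tn\begin{bmatrix}0&R_{21}^T\\R_{12}^T&0\end{bmatrix}.$$
Put $E_a:=\cS[G_a]-t\,\E\langle G_a\rangle$. Since $\langle JG_a\rangle=0$, we have $\|E_a\|\le\eta\zeta$ w.o.p. Since $\langle G_a\rangle=\pm\ii m(y_a)$, the resolvent identity reads $G_a=F_a-F_a(V+t\,\E\langle G_a\rangle)G_a$. With $Y:=G_1\wh AG_2$, Gaussian integration by parts yields
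\begin{align*}
\E G_a&=F_a+\E F_aE_aG_a,\\
\E Y&=F_1\wh A\,\E G_2+\E F_1E_1Y+\E F_1\cS[Y]G_2.
\end{align*}
By \eqref{eq:multi}, $[F_aE_aG_a]\le\zeta$ w.o.p. Thus $[\E G_a-F_a]=O(\zeta)$, which proves \eqref{eq:zigm}.

Take the trace of the second identity against $P\in\{\wh A,P_\eta\}$. The transposed part of $\cS$ contributes at most $\frac tn\E\|Y\|_2\|G_2PF_1\|_2\le\Lambda^{O(1)}t/(n\eta^2)$, which is $O(\zeta)$. The rest of $\cS$ contributes
$$\frac t{2\eta}\,\E\big[\tr(YP_\eta)\tr(G_2PF_1P_\eta)-\tr(YJP_\eta)\tr(G_2PF_1JP_\eta)\big].$$
All four traces concentrate, and $\E G_2$ may be replaced by $F_2$. Therefore, w.o.p.,
\begin{multline}\label{eq:two}
\tr YP=\tr F_1\wh AF_2P\\
+\frac t{2n}\big[\tr(Y)\tr(F_2PF_1)-\tr(JY)\tr(JF_2PF_1)\big]+O(\zeta).
\end{multline}
Take $P=P_\eta$, with both spectral parameters in the upper half-plane. Then $\tr JF_2F_1=0$, and $\langle F_2F_1\rangle$ is the difference quotient of $m^0$. This gives \eqref{eq:zigu}. Finally take $P=\wh A$, sum over the four choices of signs using $W=(G-G^*)/2\ii$, and insert \eqref{eq:traces}. This gives \eqref{eq:zigq} and \eqref{eq:zigexact}.
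\end{proof}

\subsection{Trading Gaussian noise for summands}
Fix a deterministic sequence $z_n\to z\in\Omega$. Let $\theta_1,\dots,\theta_k$ be uniform on $[0,1]$, with all of the $\theta_i,Z_i,\Gamma',N$ independent. For $s,r\ge0$ with $s+r\le1$, put
\begin{equation}\label{eq:interp}
B(s,r):=M-z_n+\sum_i\mathbf 1_{\{\theta_i\le s\}}Z_i+\sqrt{1-s}\,\Gamma'+\sqrt{cr}\,N,
\end{equation}
and $H(s,r):=\wh{B(s,r)}$. Thus $B(1,0)=M+S-z_n$, and the covariance is constant along each line $s+r=\text{const}$.

A \emph{$(\Lambda,\eta)$-observable} is a function $\cO(H)$ of the following form. It is a real constant of size $O(n)$, plus the real part of a linear combination of $O(1)$ terms
$$\langle G(w)\rangle\quad\text{or}\quad\tr G(w)PG(w')Q,\qquad P,Q\in\{\wh A,P_\eta\},$$
with coefficients $O(\Lambda)$. Here $w,w'$ are purely imaginary with $|w|,|w'|\ge\eta$.

\begin{lemma}\label{lem:zag}
There is an absolute constant $C_0$ such that the following holds whenever $\Lambda^{C_0}\le n^\eps$ and $n^{-2}\le\eta\le1$. Let $H_s:=H(s,b-s)$ for $s_0\le s\le s_1$, where $s_1\le b\le1$ and $s_1-s_0\le\Lambda\eta$. Suppose $H_s$ is $(\Lambda,\eta)$-regular for $A$ w.o.p., uniformly in $s$ and $A$. Let $\chi\ge0$ be a fixed $C^3$ function of polynomial growth with $|\chi'|+|\chi''|+|\chi'''|\le C(1+\chi)$. Then, uniformly over $(\Lambda,\eta)$-observables,
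$$\E\chi(\cO(H_{s_1}))\le(1+o(1))\,\E\chi(\cO(H_{s_0}))+o(1).$$
\end{lemma}

\begin{proof}
Put $\psi:=1+\chi\circ\cO$. Fix $s$. Let $Y_i':=\mathbf 1_{\{\theta_i\le s\}}\wh Z_i$ and $H^i:=H_s-Y_i'$, and let $Y_i$ be a fresh copy of $\wh Z_i$. Then $H^i,Y_i,Y_i'$ are independent. Increasing $s$ inserts each summand at unit rate and removes the covariance of $S$ from the Gaussian part at unit rate. As $\E Y_i=0$, we get $\frac d{ds}\E\psi(H_s)=\sum_i\E R_i$, where
$$R_i:=\psi(H^i+Y_i)-\psi(H^i)-\psi'(H^i)[Y_i]-\tfrac12\psi''(H^i+Y_i')[Y_i,Y_i].$$

\emph{Step 1: exceptional events.} We always have $|R_i|\le n^C\|Y_i\|_2^2$. Also $\sum_i\E\|Y_i\|_2^2=O(n)$, by Assumption \ref{ass}(ii). So for a large constant $p$, the times $s\ge1-n^{-p}$ contribute $o(1)$, and we discard them.

Let $D:=D_\eta(H^i)$ and $\delta:=\Lambda n^{-\eps}$. Let $\mathcal G_i$ be the event that $H^i$ is regular for the matrix $A$ in $\cO$ and that $\|Y_i\|_D,\|Y_i'\|_D\le\delta$. The law of $H^i$ is that of $H_s$ conditioned on $\{\theta_i>s\}$, an event of probability at least $n^{-p}$. Hence $H^i$ also satisfies the regularity hypothesis. By independence and Assumption \ref{ass}(i), $\mathcal G_i$ holds w.o.p. conditionally on $Y_i,Y_i'$. Therefore any terms bounded by $n^C\|Y_i\|_2^2\mathbf 1_{\mathcal G_i^c}$ have total expectation $O(n^{-10})$, however large $k$ is.

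\emph{Step 2: derivatives.} For Hermitian $E$ put
$$e(H;E):=\sum_{F,T}\|D_\eta(H)^{1/2}EFT\|_2.$$
Here $F$ runs over the resolvents of $H$ occurring in $\cO$ and their adjoints. The matrix $T$ runs over $n^{-1/2}I_{2n}$, $\wh AD_\eta(H)^{1/2}$ and $P_\eta D_\eta(H)^{1/2}$. If $H$ is regular, then $\|D_\eta(H)^{1/2}T\|_2\le2\Lambda$. Set $e_i:=e(H^i;Y_i)+e(H^i;Y_i')$.

Work on $\mathcal G_i$, where $e_i\le C\Lambda\delta$. Let $\tilde H=H^i+\vartheta E'$ with $0\le\vartheta\le1$ and $E'\in\{Y_i,Y_i'\}$. Let $\tilde F$ be the resolvent of $\tilde H$ corresponding to a resolvent $F$ of $H^i$. From $\tilde F=F-\vartheta\tilde FE'F$ and Lemma \ref{lem:pert} we obtain, for $E\in\{Y_i,Y_i'\}$,
\begin{equation}\label{eq:stab}
\|D^{1/2}E(\tilde F-F)T\|_2\le2\delta\,\|D^{1/2}E'FT\|_2.
\end{equation}
In particular $\|D^{1/2}E\tilde FT\|_2\le2e_i$.

A derivative of $\cO$ at $\tilde H$, in directions from $\{Y_i,Y_i'\}$, is a sum of traces in which the resolvents are replaced by chains $\tilde FE\tilde F\cdots E\tilde F$. Suppose the order is at least two. Then each trace contains two disjoint factors of the form $D^{1/2}E\tilde FT$ or its adjoint. Indeed, if both resolvents are differentiated, use the last $E$ of each chain. Otherwise use the first and last $E$ of the only chain. Bound these two factors in Hilbert--Schmidt norm. Every other factor is $D^{-1/2}\tilde FD^{-1/2}$ or $D^{1/2}ED^{1/2}$, of norm at most $2$ or $\delta$ respectively. In a first derivative, one of the two factors is instead $D^{1/2}T$ or its adjoint. Thus
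$$|\cO'|\le C\Lambda^2e_i,\qquad|\cO''|\le C\Lambda e_i^2,\qquad|\cO'''|\le C\Lambda\delta e_i^2.$$
For $C_0$ large this gives $|\cO'|\le1$, so $\psi(\tilde H)$ is within a constant factor of $\psi(H^i)$. The chain rule and Taylor's formula now give
\begin{equation}\label{eq:Ri}
|R_i|\le C\Lambda^{O(1)}\delta\,\psi(H^i)\,e_i^2\qquad\text{on }\mathcal G_i.
\end{equation}

\emph{Step 3: summation.} Put $a_i:=\E\,\psi(H^i)e(H^i;Y_i)^2$. By independence, $\E\,\psi(H^i)e(H^i;Y_i')^2=sa_i$. Hence $\E\,\psi(H^i)e_i^2\le4a_i$.

To sum over $i$ we move to the common point $H_s$. On $\mathcal G_i$, Lemma \ref{lem:pert} gives $D_\eta(H_s)\le C(\log n)D$. So the lemma also applies to $H_s$ and $-Y_i'$, and gives $D\le C(\log n)D_\eta(H_s)$. With \eqref{eq:stab}, this yields
$$e(H^i;Y_i)\le C(\log n)\,e(H_s;Y_i)+2\delta\,e(H^i;Y_i').$$
Square, multiply by $\psi(H^i)$, take expectations and sum. The last term contributes $O(\delta^2)\sum a_i$, which we absorb on the left. Therefore
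$$\sum_ia_i\le C(\log n)^2\,\E\Big[\psi(H_s)\sum_ie(H_s;Y_i)^2\Big]+O(n^{-10}).$$
Assumption \ref{ass}(ii) gives $\E|x^*\wh Sx'|^2\le K/n$ for unit vectors $x,x'\in\C^{2n}$. Diagonalizing a deterministic $R\ge0$, we deduce that
$$\Big\|\sum_i\E\,Y_iRY_i\Big\|=\|\E\,\wh SR\wh S\|\le2K\langle R\rangle.$$
If $H_s$ is regular, then $\|FT\|_2^2\le8\Lambda^2/\eta$. Averaging over the $Y_i$ with $H_s$ fixed therefore bounds $\sum_ie(H_s;Y_i)^2$ by $C\Lambda^3/\eta$. Combining this with \eqref{eq:Ri} and $\psi\ge1$, we find
$$\frac d{ds}\E\psi(H_s)\le\Big(\frac{C\Lambda^{O(1)}n^{-\eps}}\eta+o(1)\Big)\E\psi(H_s).$$
Since $s_1-s_0\le\min(1,\Lambda\eta)$, Gronwall's inequality completes the proof.
\end{proof}

We will use the following consequence. Let $\cO$ have coefficients and constant term $O(1)$. Applying the lemma to $\Lambda\cO$ and $\chi(x)=x_+^p$, for every $p\ge4$, and then Markov's inequality, gives
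\begin{equation}\label{eq:transfer}
\cO(H_{s_0})\le0\ \text{ w.o.p.}\quad\Longrightarrow\quad\cO(H_{s_1})\le\Lambda^{-1/2}\ \text{ w.o.p.}
\end{equation}

\subsection{Induction on the scale}
Fix $\beta\in(0,1)$ and a large integer $\ell$. Put $\kappa:=(1-\beta)/\ell$ and $t_j:=n^{-j\kappa}$, so that $t_\ell=n^{-1+\beta}$. Define the nested triangles
$$\mathcal T_j:=\{(s,r):\ s\ge1-t_j,\ r\ge0,\ s+r\le1\}.$$
Recall that $z_n\to z\in\Omega$, and set $v:=y_z/c>0$.

\begin{theorem}\label{thm:res}
Let $\ell$ be sufficiently large in terms of $\beta$ and $\eps$. Fix $1\le j\le\ell$ and $R\ge1$. Uniformly in $(s,r)\in\mathcal T_j$ and $A$, the matrix $H(s,r)$ satisfies the following w.o.p. For all $y,y'\ge t_j/R$,
\begin{equation}\label{eq:ind1}
m(y)=O(1),\qquad q_A(y,y')=O(1),\qquad\sqrt{t_j}\,u_A(y,y')=o(1).
\end{equation}
For all $y\in[t_j/R,Rt_j]$,
\begin{equation}\label{eq:ind2}
m(y)=v+o(1),\qquad q_{A_0}(y,y)=2\pi\rho(z)+o(1).
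\end{equation}
\end{theorem}

\begin{proof}
It suffices to treat deterministic $y,y'$, uniformly. Indeed, the functions are $n^C$-Lipschitz, and they are negligible when an argument exceeds $n^{10}$, so a union bound over a grid applies.

Let $0\le j<\ell$. We prove the claim for $j+1$, assuming it for $j$ if $j\ge1$. Put $\eta:=t_{j+1}/R$ and $\Lambda:=n^{2\kappa}$. Choose $\ell$ so large that $\Lambda^{C_0}\le n^\eps$ and that $\Lambda\zeta\to0$ in Lemma \ref{lem:zig}. The latter is possible since $n\eta\ge n^\beta/R$. By \eqref{eq:apriori} with $t=t_j$, the matrix $H(s,r)$ is $(\Lambda,\eta)$-regular for $A$ w.o.p., uniformly on $\mathcal T_j$ and in $A$. For $j=0$ the hypothesis of \eqref{eq:apriori} is trivial.

Every point of $\mathcal T_{j+1}$ is joined, along a line $s+r=\text{const}$ inside $\mathcal T_j$, to a point $(1-t_j,r')$ with $t_j-t_{j+1}\le r'\le t_j$. The functions $m$, $q_A$ and $\sqrt\eta\,u_A$ are observables with bounded coefficients. By \eqref{eq:transfer}, it is enough to prove the required bounds for
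$$H(1-t_j,r')=H_0+\sqrt t\,\wh N,\qquad H_0:=H(1-t_j,0),\quad t:=cr'=(c+o(1))t_j.$$

We first record what is known about $H_0$. For $j\ge1$ we have the induction hypothesis, and we set $\mathfrak m(x):=v$ for $x>0$. For $j=0$ we set $\mathfrak m(x):=\partial_yf(z,x)$. In this case $m^0,u_A^0,q_A^0$ are trivially $O(1)$ when their arguments are bounded below. Moreover, the quantities in \eqref{eq:Lder} are then $O(n^{-1/2})$-Lipschitz in the Hilbert--Schmidt norm. Assumption \ref{ass}(ii) and the singular value decomposition of $A$ give $\E|\tr A^*S|^2\le K$, so the covariance of $\Gamma'$ has norm at most $K$. By Gaussian concentration and \eqref{eq:conv}, these quantities converge w.o.p. to the corresponding derivatives of $f$ at $z$, locally uniformly in $y$.

In both cases $c\,\mathfrak m(x)/x$ decreases strictly to $0$ and equals $1$ at $x=cv$. Also $c\,\mathfrak m'(x)<c\,\mathfrak m(x)/x$. Fix $R'$ so large that $1/R'<cv<R'$ and $c\,\mathfrak m(R')/R'<1/2$. Condition on an $H_0$ that is regular for $A$ and satisfies the bounds above with parameter $R'$, for both $A$ and $\ii A$. Then $m^0(xt_j)\to\mathfrak m(x)$ uniformly on $[1/R',R']$. The derivatives converge too, since $|(m^0)''(y)|\le2m^0(y)/y^2$.

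Apply Lemma \ref{lem:zig}. For $y\ge\eta$ and the corresponding $\omega$, \eqref{eq:zigm} gives
$$\omega-t\,m^0(\omega)=(1+o(1))\,y.$$
As $m^0(\omega)/\omega$ is decreasing, this forces $\omega\ge(cv-o(1))t_j$. If $y\le Rt_{j+1}$, it forces $\omega=(cv+o(1))t_j$. The two claims about $m$ now follow from \eqref{eq:zigm}.

Next, $1-t(m^0)'$ is bounded below by a positive constant on $[(cv-o(1))t_j,\infty)$. Up to $R't_j$ this follows from the convergence of the derivatives. Beyond $R't_j$ it follows from $(m^0)'(\omega)\le m^0(\omega)/\omega$ and monotonicity. Hence \eqref{eq:zigu} gives
$$\sqrt{t_j}\,|u_A|\le C\sqrt{t_j}\,|u_A^0|+o(1),$$
and likewise for $\ii A$. The right side is $O(1)$ if $j=0$ and $o(1)$ if $j\ge1$. Thus $\sqrt{t_{j+1}}\,u_A=o(1)$, and $q_A=O(1)$ by \eqref{eq:zigq}.

Finally let $y=y'\le Rt_{j+1}$. If $j\ge1$, then \eqref{eq:zigq} gives $q_{A_0}=q_{A_0}^0+o(1)=2\pi\rho(z)+o(1)$. If $j=0$, then $\omega\to y_z$. In that case \eqref{eq:zigexact}, \eqref{eq:zigu} and \eqref{eq:Lder} show that $q_{A_0}$ converges to the right side of \eqref{eq:rho}.
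\end{proof}

\begin{remark}\label{rem:gauss}
Replace the sum over $i$ in \eqref{eq:interp} by $\sqrt s$ times an independent copy of $\Gamma$. The law of $H(s,r)$ is then constant along each line $s+r=\text{const}$, and Lemma \ref{lem:zag} is trivial. Assumption \ref{ass}(i) is used only in that lemma. So Theorem \ref{thm:res} and everything below also hold with $\Gamma$ in place of $S$.
\end{remark}

\section{The least singular value}\label{sec:lsv}

We first treat a matrix with a small Gaussian component. For it we use a weighted form of the argument of Sankar, Spielman and Teng \cite{SST}. We then remove the component with Lemma \ref{lem:zag}.

\begin{proof}[Proof of Theorem \ref{thm:local}(c)]
By compactness it suffices to consider a sequence $z_n\to z\in\Omega$. Take $\beta$ small in terms of $\eps$ and $\delta$, and put $\Lambda:=n^\beta$ and $\eta:=t_\ell=\Lambda/n$. Write
$$B:=B(1-\eta,\eta)=B_0+\sqrt{c\eta}\,N,\qquad B_0:=B(1-\eta,0).$$
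Let $D_1$ be the upper left block of $D_\eta(\wh{B_0})$. By Theorem \ref{thm:res} and \eqref{eq:apriori}, $\tr D_1=O(n\log n)$ w.o.p. Condition on such a $B_0$. Then $B$ is almost surely invertible.

We claim that, for every deterministic $x\in\C^n$,
\begin{equation}\label{eq:sst}
\Prob\big(\|B^{-1}x\|>\Lambda\sqrt{n/\eta}\,\|x\|\big)=O(1/\Lambda).
\end{equation}
Splitting $x$ into real and imaginary parts and using the orthogonal invariance of $N$, we may take $x$ to be the first basis vector. Then $1/\|B^{-1}x\|$ is the modulus of the inner product of the first row of $B$ with a unit normal to the other rows. Given those rows, the real or the imaginary part of this inner product is Gaussian with variance at least $c\eta/2n$. This proves \eqref{eq:sst}.

Let $\sigma:=\sigma_n(B)$, with unit left singular vector $\xi$. If $\sigma\le\eta$, Lemma \ref{lem:dom} gives, w.o.p.,
$$\Lambda^5\,\xi^*D_1\xi\ge(\sigma^2+\eta^2)^{-1/2}\ge\frac1{2\eta}.$$
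Take $x:=D_1^{1/2}g$, where $g$ is an independent standard complex Gaussian vector. Outside an event of probability $o(1)$, either $\sigma>\eta$ or
$$\frac{\Lambda^{-3}\eta^{-1/2}}\sigma\le\frac{|\xi^*x|}\sigma\le\|B^{-1}x\|\le\Lambda\sqrt{n/\eta}\,\|x\|\le\Lambda^2n\,\eta^{-1/2}.$$
Hence $\sigma\ge\sigma_*:=\Lambda^{-5}/n$ with probability $1-o(1)$.

Now put $\eta_*:=\Lambda^{-6}/n$, and consider the observable
$$\cO:=2n\eta_*\,m(\eta_*)=\sum_{j=1}^n\frac{2\eta_*^2}{\sigma_j^2+\eta_*^2}.$$
If $\sigma_n\ge\sigma_*$, then $\sigma_j^{-2}\le2(\eta/\sigma_*)^2(\sigma_j^2+\eta^2)^{-1}$ for all $j$. In that case $\cO\le4\Lambda^{-2}n\eta\,m(\eta)$. By Theorem \ref{thm:res}, $\cO(H(1-\eta,\eta))\to0$ in probability.

The segment from $(1-\eta,\eta)$ to $(1,0)$ lies in $\mathcal T_\ell$, and $\eta/\eta_*=\Lambda^7$. So by Theorem \ref{thm:res} and \eqref{eq:apriori}, Lemma \ref{lem:zag} applies on this segment with parameters $(\Lambda^8,\eta_*)$, provided $\beta$ is small. Take a smooth $\chi$ with values in $[0,1]$ that vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$. Since $\sigma_n\le\eta_*$ implies $\cO\ge1$,
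$$\Prob\big(\sigma_n(M+S-z_n)\le n^{-1-6\beta}\big)\le\E\chi(\cO(H(1,0)))=o(1).$$
Choosing $6\beta\le\delta$ finishes the proof.
\end{proof}

\section{Completing the proof}\label{sec:complete}

The last ingredient is deterministic. It is proved in Appendix \ref{sec:mass}.

\begin{lemma}\label{lem:mass}
We have $\rho\ge0$ and $\int_\Omega\rho\,d^2z=1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:local}(a) and (b)]
Write $\mathbb D(w,r)$ for the closed disk with center $w$ and radius $r$. Fix $0<a<1/2$ and a disk $\mathcal K:=\mathbb D(z_0,3r_0)\subset\Omega$. Let $\varphi$ be smooth and supported in the unit disk. For $n^{-a}\le r\le r_0$, possibly depending on $n$, put $\varphi_r(z):=r^{-2}\varphi((z-z_0)/r)$. We will show that
\begin{equation}\label{eq:goal}
\int\varphi_r\,d\mu_X-\int\varphi_r\,\rho\,d^2z\longrightarrow0\quad\text{in probability.}
\end{equation}
Taking $r$ to be a constant multiple of $n^{-a}$ gives (b). Taking $r=r_0$ and using a partition of unity gives vague convergence on $\Omega$. By Lemma \ref{lem:mass} no mass is left over, so (a) follows.

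Choose $0<\beta<1-2a$ and put $\eta:=n^{-1+\beta}$. Set $\Phi(z):=L(X-z;\eta)-L(X-z;0)\ge0$. Since $\Delta_zL(X-z;0)=2\pi\mu_X$,
$$2\pi\int\varphi_r\,d\mu_X=\int\varphi_r\,\Delta_zL(X-z;\eta)\,d^2z-\int\Phi\,\Delta\varphi_r\,d^2z.$$
Theorem \ref{thm:res} holds for every convergent sequence in $\mathcal K$, hence uniformly on $\mathcal K$. By \eqref{eq:Lder} and a union bound over a fine grid, w.o.p.
\begin{equation}\label{eq:unif}
\Delta_zL(X-z;\eta)=2\pi\rho(z)+o(1)\quad\text{and}\quad m(\eta)=O(1)\quad\text{for all }z\in\mathcal K.
\end{equation}
As $|\Delta\varphi_r|\le Cr^{-4}$, it remains to show that $r^{-4}\int_{\mathbb D(z_0,r)}\Phi\to0$ in probability.

Call $z$ \emph{good} if $\sigma_n(X-z)\ge n^{-2}$. We have $\Phi(z)=\int_0^\eta m(y)\,dy$. For $y\le\eta$, both $m(y)\le\eta\,m(\eta)/y$ and $m(y)\le y/\sigma_n^2$ hold. Splitting the integral at $n^{-3}$ gives $\Phi(z)\le C\eta\log n$ at good points.

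By part (c) and Fubini's theorem, the fraction of $\mathbb D(z_0,2r)$ that is not good tends to zero in probability. Fix $h\in(0,1/4)$, and cover $\mathbb D(z_0,r)$ by $O(h^{-2})$ disks of radius $hr$ centered in it. With probability $1-o(1)$, each of these contains a good point $w$, and so lies in $\mathbb D(w,2hr)$. By \eqref{eq:unif}, $\Delta\Phi\le C$ on $\mathcal K$ as a distribution. Thus $\Phi(z)-C|z-w|^2$ is superharmonic, and the mean of $\Phi$ over $\mathbb D(w,2hr)$ is at most $\Phi(w)+Ch^2r^2$. Summing over the cover and using $\Phi\ge0$, we obtain
$$r^{-4}\int_{\mathbb D(z_0,r)}\Phi\,d^2z\le C\Big(\frac{\eta\log n}{r^2}+h^2\Big).$$
The first term tends to zero by the choice of $\beta$, and $h$ is arbitrary. This proves \eqref{eq:goal}.
\end{proof}

\appendix

\section{The mass of the bulk}\label{sec:mass}

We regularize the density, as in \cite{BYZ}, and show that the regularized densities vanish in the limit almost everywhere outside $\Omega$.

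\begin{proof}[Proof of Lemma \ref{lem:mass}]
Put $I_p(z,y):=\int(x^2+y^2)^{-p}\,\nu_z(dx)$ for $p=1,2$. Then $\partial_yf=yI_1$ and $\partial_y^2f=I_1-2y^2I_2$. Differentiating at finite $n$, applying H\"older's inequality for traces, and passing to the limit, we obtain
\begin{equation}\label{eq:Ibounds}
\begin{gathered}
0\le\Delta_zf\le2y^2I_2,\qquad|\nabla_z^2I_1|\le CI_2,\\
|\nabla_zI_1|\le2\int\frac{x\,\nu_z(dx)}{(x^2+y^2)^2}\le2\sqrt{I_1I_2}.
\end{gathered}
\end{equation}
For $0<\eta\le1$, let $U_\eta(z):=\max_{y>0}\{f(z,y)-(y-\eta)^2/2c\}$. The maximum is attained at the unique root $y=y(z,\eta)$ of $\eta/y+cI_1(z,y)=1$. This root is smooth in $z$ and is at most $1+\sqrt c$. Implicit differentiation gives
\begin{equation}\label{eq:rhoeta}
2\pi\rho_\eta:=\Delta U_\eta=\Delta_zf+\frac{y^2|\nabla_zI_1|^2}{(1/c-I_1)+2y^2I_2}.
\end{equation}
Since $I_1\le1/c$ at the root, \eqref{eq:Ibounds} shows that $0\le2\pi\rho_\eta\le4/c$.

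By Jensen's formula, the mean of $f(\cdot,\eta)$ over $|z|=R$ is at least $\log R$. With \eqref{eq:fn}, the mean of $U_\eta$ over this circle lies between $\log R$ and $\log(R+C)$. As a function of $\log R$, this mean is convex with slope $\int_{|z|\le R}\rho_\eta$. Hence the $\rho_\eta$ form a tight family of probability densities. On $\Omega$ we have $y(z,\eta)\to y_z$ as $\eta\to0$, so $\rho_\eta\to\rho$ there. By bounded convergence, it remains to show that $\rho_\eta\to0$ almost everywhere outside $\Omega$.

Let $z\notin\Omega$. Then $I_1(z,0)\le1/c$ and $y=y(z,\eta)\to0$. By dominated convergence $y^2I_2\to0$, so the first term of \eqref{eq:rhoeta} tends to zero. For the second term there are three cases.

If $I_1(z,0)<1/c$, the denominator is bounded below, while the numerator is at most $4y^2I_1I_2\to0$.

If $I_2(z,0)=\infty$, we use the fact that the second term is at most $|\nabla_zI_1|^2/2I_2$. For each $h>0$,
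$$|\nabla_zI_1|\le2h^{-3}+2\Big(I_2\int_{x<h}x^{-2}\,\nu_z(dx)\Big)^{1/2}.$$
Letting $y\to0$ and then $h\to0$ shows that $|\nabla_zI_1|^2/I_2\to0$.

Otherwise $z$ lies in $\mathcal E_R:=\{I_1(\cdot,0)=1/c,\ I_2(\cdot,0)\le R\}$ for some integer $R$. We may assume that $z$ is a Lebesgue density point of this set. On $\mathcal E_R$ we have $|I_1(\cdot,y)-1/c|\le Ry^2$. Singular values are $1$-Lipschitz in $z$, so $I_2(\cdot,y)\le CR$ on $\mathbb D(z,y)$. Taylor's formula and \eqref{eq:Ibounds} give
$$|\nabla_zI_1(z,y)\cdot(z'-z)|\le CRy^2\qquad\text{for all }z'\in\mathcal E_R\cap\mathbb D(z,y).$$
As $z$ is a density point, this implies $|\nabla_zI_1(z,y)|\le CRy$ for small $y$. Since $I_2\ge I_1^2$ is bounded below, $|\nabla_zI_1|^2/I_2\to0$ in this case too.
\end{proof}

\end{document}
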